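\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\title[A rational self-map of a hyper-K\"ahler tenfold]{On a rational self-map of the hyper-K\"ahler tenfold attached to a cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyper-K\"ahler varieties; Rational self-maps; Lagrangian fibrations; Pfaffian cubics; Algebraic cycles}

\begin{document}

\begin{abstract}
We construct a dominant rational self-map of degree $1024$ on the hyper-K\"ahler tenfold of O'Grady type which compactifies the twisted intermediate Jacobian fibration of a smooth cubic fourfold. For a very general cubic, no iterate of this map preserves the Lagrangian fibration or any other rational fibration. The map comes from the degenerate members of a Lagrangian family of triangles, which we define by means of Pfaffians.
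\end{abstract}

\maketitle

\section*{Introduction}

A hyper-K\"ahler manifold is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form $\sigma$. A surjective morphism from such a manifold to itself is \'etale, hence an automorphism. A dominant \emph{rational} self-map can have degree greater than one, and it is an open problem to decide which projective hyper-K\"ahler manifolds carry such a map.

According to Chen \cite{Chen}, a very general projective K3 surface carries none. The basic constructions in the literature are the following (compare the examples in \cite{Verni}).

\begin{enumerate}
\item A self-map of a surface induces self-maps of its Hilbert schemes of points, and an isogeny of an abelian surface induces self-maps of its generalised Kummer varieties.
\item The generic fibre of a Lagrangian fibration is a torsor under an abelian variety, and one can multiply by a suitable integer in the fibres.
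\item (Voisin, \cite{V04}) A general line on a cubic fourfold lies in a unique plane tangent to the cubic along the line. Taking the residual line defines a self-map of degree $16$ of the variety of lines. Amerik and Voisin \cite{AV} used it to prove potential density of rational points on some of these fourfolds.
\end{enumerate}

For O'Grady's ten-dimensional deformation type \cite{OG}, only the second construction applies. We settle the question whether manifolds of this type can have other self-maps of degree greater than one. We work with the tenfold $J$ attached to a smooth cubic fourfold $Y$. It has a Lagrangian fibration $\pi:J\to\P^5$, whose general fibres are torsors under the intermediate Jacobians of the hyperplane sections of $Y$.

\begin{theoremA}[Theorem \ref{th_map}]
For every smooth cubic fourfold $Y$ there is a dominant rational map $\Phi:J\dashrightarrow J$ of degree $1024$ with $\Phi^*\sigma=-2\sigma$. If $Y$ is very general, then no iterate of $\Phi$ preserves a non-trivial rational fibration, and the orbit of a very general point is Zariski dense.
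\end{theoremA}

For very general $Y$, every fibration of $J$ by abelian varieties is birationally equivalent to $\pi$ (Lemma \ref{l_dich}). So $\Phi$ is not a composition of fibrewise maps and birational automorphisms. The tenfold is then birational to a singular symplectic variety of Picard number one, which inherits the map. The smooth tenfolds $J$ have Picard number at least two, and we do not treat the smooth manifolds of O'Grady type with Picard number one.

A general point of $J$ is a hyperplane section of $Y$ with a Pfaffian equation. If the equation of $Y$ is written as $\Pf(A)+l_1l_2l_3$, the three hyperplanes $l_i=0$ give three such points, which we call a triangle. The corresponding $1$-cycles add up to the restriction of a cycle of $\P^5$, and Mumford's theorem then shows that the triangles form an isotropic family. This way of obtaining isotropy is used by Voisin \cite{V04} for lines and by Bazhov \cite{Ba} for the Debarre--Voisin fourfolds. The graph of $\Phi$ consists of the triangles with $l_1=l_2$.

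The closest earlier construction is Voisin's generalisation of (3) to $r$-planes in a general cubic hypersurface in $\binom{r+3}{2}$ variables \cite{V04}, studied further by Bai \cite{Bai}. Our formula is the same residual construction, applied with $r=4$ to a singular cubic in $6+15$ variables and taken modulo $SL_6$. The study of invariant fibrations adapts an argument of Amerik and Campana \cite{AC}.

\section{The construction and the main statements}

\subsection{Construction}

We work over $\C$. Let $V$ be a vector space of dimension $6$ and let $Y\subset\P(V)$ be a smooth cubic with equation $F\in\Sym^3V^*$ and hyperplane class $h$. A non-zero $x\in V^*$ defines a hyperplane $H_x\subset V$ and a cubic threefold $X_x=Y\cap\P(H_x)$. Put $B=\P(V^*)$, and let $B^o\subset B$ be the open set where $X_x$ is smooth.

On a smooth cubic threefold, the Abel--Jacobi map identifies the group of $1$-cycles of degree zero modulo rational equivalence with the intermediate Jacobian (see \cite{BS}). The classes of $1$-cycles of degree $5$ on the threefolds $X_x$ therefore form a torsor $J^o\to B^o$ under the family of intermediate Jacobians. The maps $z\mapsto 2h^2-z$ and $z\mapsto z-h^2$ identify it with the torsors of cycles of degree $1$ and $2$. For $z\in J^o$ we denote by $[z]\in\CH_1(Y)_\Q$ the class of $z$ on $Y$. When $F$ varies among the smooth cubics, the varieties $J^o$ form a smooth family $\mathcal J^o$.

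The untwisted family was compactified in \cite{LSV,Sa}. We use the twisted version.

\begin{theorem}[\cite{V18}, \cite{LPZ}]
\label{th_J}
For every smooth $Y$ there is a projective hyper-K\"ahler manifold $J$ of O'Grady's ten-dimensional type, with a Lagrangian fibration $\pi:J\to B$, which is birational to $J^o$ over $B$. It is also birational to a hyper-K\"ahler manifold $\widetilde M$ which resolves a singular projective symplectic variety $M$, and the resolution $\widetilde M\to M$ contracts a divisor.
\end{theorem}

By \cite{Ra} we have $b_2(J)=24$.

Let $\Lambda=\bigwedge^2\C^6$ be the space of skew-symmetric $6\times6$ matrices, and let $\Pf$ be the Pfaffian, a cubic form on $\Lambda$. A \emph{Pfaffian representation} of $X_x$ is a linear map $a:H_x\to\Lambda$ with $\Pf(a)=F|_{H_x}$. We regard $a$ as a matrix of linear forms and define a sheaf $E_a$ by
$$
0\to\cO_{\P(H_x)}(-1)^6\xrightarrow{\ a\ }\cO_{\P(H_x)}^6\to E_a\to0.
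$$

\begin{theorem}[\cite{MT,IM,Dr}; see also \cite{B00,B02}]
\label{th_inst}
Assume that $X_x$ is smooth. Then $E_a$ is a vector bundle of rank $2$ on $X_x$, with $c_1(E_a)=2h$ and with $c_2(E_a)$ of degree $5$. The points
$$
j(x,a)=c_2(E_a)
$$
fill a dense open subset of the fibre of $J^o$ over $[x]$. Two Pfaffian representations $a,a'$ give the same point if and only if $a'=ga\,{}^tg$ for some $g\in SL_6$.
\end{theorem}

Suppose that
\begin{equation}
\label{eq_triangle}
F=\Pf(A)+l_1l_2l_3,
\end{equation}
where $A:V\to\Lambda$ is linear and $[l_1],[l_2],[l_3]\in B^o$ are not necessarily distinct. Then $A$ restricts to a Pfaffian representation of each $X_{l_i}$. We say that the three points
$$
z_i=j\bigl(l_i,A|_{H_{l_i}}\bigr)\in J^o
$$
form a \emph{Pfaffian triangle}.

We now define the self-map. For $N\in\Lambda$ let $Q_N$ be the derivative of $\Pf$ in the direction $N$. It is a quadratic form on $\Lambda$. We call a linear map $a:H_x\to\Lambda$ \emph{regular} if the linear map
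$$
\Lambda\to\Sym^2H_x^*,\qquad N\mapsto Q_N(a),
$$
between two spaces of dimension $15$, is bijective.

Let $a$ be a regular Pfaffian representation of $X_x$. Choose an extension $A_0:V\to\Lambda$ of $a$ and write $F=\Pf(A_0)+xq$. The other extensions are $A_0+xN$ with $N\in\Lambda$, and
$$
F-\Pf(A_0+xN)\equiv x\bigl(q-Q_N(A_0)\bigr)\pmod{x^2}.
$$
By regularity, exactly one extension $A$ of $a$ satisfies
\begin{equation}
\label{eq_tangent}
F=\Pf(A)+x^2y\qquad\text{for some }y\in V^*.
\end{equation}
We say that the triple $(F,x,a)$ is \emph{good} if $a$ is regular, $y\neq0$, and $Y$, $X_x$, $X_y$ are smooth. For a good triple we put
\begin{equation}
\label{eq_Phi}
\Phi\bigl(j(x,a)\bigr)=j\bigl(y,A|_{H_y}\bigr).
\end{equation}

\subsection{Main statements}

Following Voisin \cite{Vtri}, a \emph{triangle variety} for $J$ is a subvariety of $J^3$ which is Lagrangian for $pr_1^*\sigma+pr_2^*\sigma+pr_3^*\sigma$, dominates each factor, and is generically finite onto its image under each of the three projections to $J^2$. Triangle varieties defined by the group law of a Lagrangian fibration lie over the small diagonal of $B^3$. The Pfaffian triangles behave in the opposite way. Let $T\subset J^3$ be the closure of the set of Pfaffian triangles.

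\begin{theorem}
\label{th_tri}
\begin{enumerate}
\item\label{tri_1} For every smooth $Y$ and every Pfaffian triangle,
$$
[z_1]+[z_2]+[z_3]=5h^3\quad\text{in }\CH_1(Y)_\Q.
$$
\item\label{tri_2} For general $Y$, the set $T$ is non-empty. Each of its irreducible components is a triangle variety, and is generically finite and dominant over $B^3$.
\end{enumerate}
\end{theorem}

A \emph{non-trivial rational fibration} of $J$ is a dominant rational map $g:J\dashrightarrow S$ with $0<\dim S<10$. A self-map $\Psi$ \emph{preserves} it if $g\circ\Psi=\psi\circ g$ for some $\psi:S\dashrightarrow S$.

\begin{theorem}
\label{th_map}
\begin{enumerate}
\item\label{map_1} For every smooth $Y$ there is a dominant rational map $\Phi:J\dashrightarrow J$ with $\Phi^*\sigma=-2\sigma$ and $\deg\Phi=1024$. For general $Y$ it is given by \eqref{eq_Phi}.
\item\label{map_2} For general $Y$, the map $(\pi,\pi\circ\Phi):J\dashrightarrow B\times B$ is dominant, hence generically finite.
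\item\label{map_3} For very general $Y$, no iterate $\Phi^k$ with $k\geq1$ preserves a non-trivial rational fibration. The forward orbit of a very general point of $J$ is Zariski dense.
\end{enumerate}
\end{theorem}

\section{Proofs of the theorems}

We first deduce the two theorems from Proposition \ref{p_sum} and Lemmas \ref{l_form}--\ref{l_spec}, which are proved in the two subsections below.

Let $\mathcal R$ be the variety of all triples $(F,x,a)$ with $x\neq0$ and $\Pf(a)=F|_{H_x}$, with no smoothness condition. The pairs $(x,a)$ form a vector bundle over $V^*\smallsetminus\{0\}$. For fixed $(x,a)$, the form $F$ runs through an affine space under $x\cdot\Sym^2V^*$. Hence $\mathcal R$ is irreducible. By Theorem \ref{th_inst}, the map $j:\mathcal R\dashrightarrow\mathcal J^o$ is dominant.

\begin{proof}[Proof of Theorem \ref{th_tri}]
Item (\ref{tri_1}) is Proposition \ref{p_sum}.

Let $\mathcal T$ be the set of quadruples $(A,l_1,l_2,l_3)$, with $l_i\neq0$, such that the cubic \eqref{eq_triangle} and its three sections $X_{l_i}$ are smooth. It is open in an affine space. By Lemma \ref{l_dom} it is non-empty, and the maps
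$$
\mathcal T\to\Sym^3V^*\times B^3,\qquad z_i:\mathcal T\to\mathcal J^o\quad(i=1,2,3)
$$
are dominant. These four maps are submersive on a dense open subset of $\mathcal T$. For general $F$, this subset is dense in the fibre $\mathcal T_F$. Hence every component of $\mathcal T_F$, and so every component $T'$ of $T$, dominates $B^3$ and each factor $J$. In particular $\dim T'\geq15$.

By (\ref{tri_1}) and Lemma \ref{l_form}, the form $\sum pr_i^*\sigma$ vanishes on $T'$. So $\dim T'=15$, the variety $T'$ is Lagrangian, and $T'\to B^3$ is generically finite.

Finally, let $(0,0,\xi)$ be a tangent vector to $T'$ at a general point. It is orthogonal to the whole tangent space of $T'$, which projects onto the tangent space of the third factor. Thus $\xi=0$, and $pr_{12}$ is generically finite on $T'$. The other two projections are treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_map}]
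(\ref{map_1}) On the open subset of $\mathcal R$ where $a$ is regular, the solution $(A,y)$ of \eqref{eq_tangent} is a regular function of $(F,x,a)$. The good triples therefore form an open subset of $\mathcal R$. It is non-empty by Lemma \ref{l_dom}, so its image in $\mathcal J^o$ is dense.

Suppose that two good triples $(F,x,a)$ and $(F,x',a')$ have the same image. Then $x'$ is proportional to $x$, and $a'=ga\,{}^tg$ with $g\in SL_6$. Since $\Pf$ is $SL_6$-invariant, the uniqueness in \eqref{eq_tangent} gives $A'=gA\,{}^tg$ and $[y']=[y]$. So the right-hand side of \eqref{eq_Phi} depends only on $j(x,a)$. The resulting map has a constructible graph. As the characteristic is zero, it is a morphism on a dense open subset $\mathcal U\subset\mathcal J^o$. For general $Y$ we obtain $\Phi:J\dashrightarrow J$.

By \eqref{eq_tangent}, the triple $(z,z,\Phi(z))$ is a Pfaffian triangle for $z\in\mathcal U$. Proposition \ref{p_sum} gives
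$$
2[z]+[\Phi(z)]=5h^3,
$$
and Lemma \ref{l_form} gives $2\sigma+\Phi^*\sigma=0$. By Lemma \ref{l_spec}, a rational self-map with this property exists for every smooth $Y$. Since $\Phi^*\sigma^5\neq0$, it is dominant. Integrating the equality $\Phi^*(\sigma\wedge\bar\sigma)^5=4^5(\sigma\wedge\bar\sigma)^5$ over $J$ gives $\deg\Phi=4^5=1024$.

\smallskip
(\ref{map_2}) Consider the affine space of triples $(A,x,y)$ and put $F=\Pf(A)+x^2y$. Impose that $(F,x,A|_{H_x})$ is good and that $z=j(x,A|_{H_x})$ lies in $\mathcal U$. This defines an open subset, which is non-empty because every good triple arises in this way. On it we have $\pi(z)=[x]$ and $\pi(\Phi(z))=[y]$. By Lemma \ref{l_dom}, this subset dominates $\Sym^3V^*\times B\times B$. The assertion follows for general $F$.

\smallskip
(\ref{map_3}) Put $K=\C(J)$ and $K_\pi=\pi^*\C(B)$. By (\ref{map_2}),
\begin{equation}
\label{eq_fields}
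K_\pi\cap\Phi^*K_\pi=\C.
\end{equation}

We first show that every $u\in K$ with $\Phi^*u=u$ is constant. Suppose not. Let $g:J\dashrightarrow S$ be the map to the curve whose function field is the algebraic closure of $\C(u)$ in $K$. The map $\Phi$ induces a self-map $\psi$ of $S$ with $u\circ\psi=u$, so $\deg\psi=1$. By \eqref{eq_fields} we have $u\notin K_\pi$, so the general fibre of $g$ is of general type by Lemma \ref{l_dich}. Lemma \ref{l_gt} now gives $\deg\Phi=\deg\psi=1$, which is false.

Every iterate $\Psi=\Phi^k$ has the same property. Indeed, if $\Psi^*u=u$, then the elementary symmetric functions of $u,\Phi^*u,\dots,(\Phi^{k-1})^*u$ are $\Phi$-invariant, hence constant. So $u$ is constant.

Suppose now that $\Psi$ preserves a non-trivial rational fibration. This means that $\Psi^*L\subset L$ for a subfield $\C\subset L\subset K$ of transcendence degree between $1$ and $9$. The field $\Phi^*L$ has the same properties. By \eqref{eq_fields}, the fields $L$ and $\Phi^*L$ are not both contained in $K_\pi$, so we may assume that $L\not\subset K_\pi$. We may also replace $L$ by its algebraic closure in $K$. The general fibre of the corresponding fibration is then irreducible, and it is of general type by Lemma \ref{l_dich}. Lemma \ref{l_gt} produces a non-constant $\Psi$-invariant function, a contradiction.

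If a dominant rational self-map of a complex projective variety has no non-constant invariant function, then the orbit of a very general point is Zariski dense \cite[Th\'eor\`eme 4.1]{AC}. This gives the last assertion.
\end{proof}

\subsection{Technical lemmas: Pfaffians and cycles}

\begin{proposition}
\label{p_sum}
For every Pfaffian triangle on a smooth cubic $Y$, we have $[z_1]+[z_2]+[z_3]=5h^3$ in $\CH_1(Y)_\Q$.
\end{proposition}

\begin{proof}
Let $A$ and $l_i$ be as in \eqref{eq_triangle}. The restriction of $\Pf(A)$ to $H_{l_i}$ equals that of $F$, so it is non-zero. In particular, on $\P(V)$ we have an exact sequence
$$
0\to\cO(-1)^6\xrightarrow{\ A\ }\cO^6\to\mathcal E\to0.
$$
The sheaf $\mathcal E$ is Cohen--Macaulay of dimension $4$ and is annihilated by $\Pf(A)$. No $l_i$ divides $\Pf(A)$, so each $l_i$ is a non-zero-divisor on $\mathcal E$. The quotient $\mathcal E/l_i\mathcal E(-1)$ is $\iota_{i*}E_i$, where $\iota_i$ denotes the inclusion of $X_{l_i}$ and $E_i$ is the bundle defining $z_i$.

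The form $F$ acts on $\mathcal E$ as $l_1l_2l_3$. Hence $\mathcal E|_Y=\mathcal E/l_1l_2l_3\,\mathcal E(-3)$, and this sheaf has a filtration with quotients
$$
\iota_{1*}E_1,\qquad \iota_{2*}E_2(-1),\qquad \iota_{3*}E_3(-2).
$$
On the other hand, $\Pf(A)=-l_1l_2l_3$ does not vanish identically on $Y$, so the resolution of $\mathcal E$ remains exact on $Y$. Therefore
$$
\sum_{i=1}^3\ch\bigl(\iota_{i*}E_i(1-i)\bigr)=6(1-e^{-h})\quad\text{in }\CH^*(Y)_\Q.
$$

By Grothendieck--Riemann--Roch,
$$
\ch\bigl(\iota_{i*}E_i(1-i)\bigr)=\iota_{i*}\Bigl(\ch(E_i)\,e^{(1-i)h}\,\frac{1-e^{-h}}{h}\Bigr).
$$
Since $\ch(E_i)=2+2h+(2h^2-c_2(E_i))+\cdots$, the codimension $3$ part of this class is $-[z_i]$ plus a multiple of $h^3$. Thus $\sum[z_i]$ is a multiple of $h^3$. Its degree is $15$, and the degree of $h^3$ is $3$.
\end{proof}

Fix a generator $\eta$ of $H^1(Y,\Omega_Y^3)$. Let $S$ be a smooth variety and let $Z\in\CH^3(S\times Y)_\Q$. The class of $Z$ in $H^3(S\times Y,\Omega^3)$ has a component in $H^0(S,\Omega^2_S)\otimes H^3(Y,\Omega^1_Y)$. Pairing it with $\eta$ gives a $2$-form $Z^*\eta$ on $S$. This form is additive in $Z$ and compatible with pull-back. By the generalised Mumford theorem \cite{M,BS}, it vanishes if the class $Z_s\in\CH_1(Y)_\Q$ does not depend on $s$.

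The following description of $\sigma$ is known (compare \cite{LSV,V18}). We include a proof of the version that we need.

\begin{lemma}
\label{l_form}
For every smooth $Y$ there is a cycle $\mathcal Z\in\CH^3(J^o\times Y)_\Q$ with $\mathcal Z_z=[z]$ for all $z\in J^o$, and $\mathcal Z^*\eta$ is a non-zero multiple of $\sigma$.

Consequently, let $f_1,\dots,f_m:S\to J^o$ be morphisms from a smooth variety. If $\sum_i[f_i(s)]$ does not depend on $s$, then $\sum_if_i^*\sigma=0$.
\end{lemma}

\begin{proof}
Let $\mathcal X\to B^o$ be the family of smooth hyperplane sections. By Theorem \ref{th_inst}, there is a family of Pfaffian representations whose base is finite \'etale, of some degree $d$, over a dense open subset of $J^o$. Push forward the second Chern class of the corresponding family of bundles, and extend the result to a cycle $Z'$ of codimension $2$ on $J^o\times_{B^o}\mathcal X$. The Abel--Jacobi invariant of $Z'_z-d\,z$ vanishes for general $z$, hence for all $z$ by continuity. We take for $\mathcal Z$ the image of $\frac1dZ'$ in $J^o\times Y$.

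The cycle $\mathcal Z$ extends to a smooth compactification of $J^o$, and so does the form $\mathcal Z^*\eta$. This form is therefore a multiple of $\sigma$.

To see that it is non-zero, let $P$ be the variety of pairs $(\ell,[x])$, where $[x]\in B^o$ and $\ell$ is a line on $X_x$. It is smooth of dimension $7$. The fibres of its projection to the fourfold of lines of $Y$ have dimension at most $3$, so this projection is dominant. Map $P$ to $J^o$ by $(\ell,[x])\mapsto2h^2-\ell$. The pull-back of $\mathcal Z^*\eta$ is the opposite of the form induced by the universal line. The latter is the pull-back of the symplectic form of the variety of lines \cite{BD}, so it is non-zero.

For the last assertion, apply Mumford's theorem to $\sum_i(f_i\times\mathrm{id})^*\mathcal Z$.
\end{proof}

\begin{lemma}
\label{l_reg}
A general linear map $a:\C^5\to\Lambda$ is regular, and $\Pf(a)$ defines a smooth cubic threefold.
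\end{lemma}

\begin{proof}
A general $a$ is injective. It is regular unless its image $U\in Gr(5,\Lambda)$ is isotropic for some $Q_N$ with $N\neq0$.

Up to a constant, $Q_N(w)=N\wedge w\wedge w$. The group $GL_6$ has three orbits on $\P(\Lambda)$, of dimensions $8$, $13$ and $14$. They are represented by
$$
e_1\wedge e_2,\qquad e_1\wedge e_2+e_3\wedge e_4,\qquad e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6.
$$
Put $P_{ijkl}=w_{ij}w_{kl}-w_{ik}w_{jl}+w_{il}w_{jk}$. The corresponding quadratic forms are
$$
P_{3456},\qquad P_{3456}+P_{1256},\qquad P_{3456}+P_{1256}+P_{1234},
$$
and their ranks are $6$, $10$ and $15$.

Fix a quadratic form of rank $r$ on $\Lambda$. The subspaces $U$ meeting its kernel in dimension exactly $i$ have codimension $i(r-5+i)$ in $Gr(5,\Lambda)$, if they exist. Isotropy of the $(5-i)$-dimensional image of $U$ in the non-degenerate quotient imposes $\binom{6-i}{2}$ further conditions. The sum
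$$
i(r-5+i)+\binom{6-i}{2},\qquad 0\leq i\leq5,
$$
is at least $12$ for $r=6$, and at least $15$ for $r=10$ and $r=15$. In each case it exceeds the dimension of the orbit. So a general $U$ is isotropic for no $Q_N$ with $N\neq0$.

At a regular $a$, the image of the differential of $a\mapsto\Pf(a)$ contains the products of linear forms with all the quadrics $Q_N(a)$. So the differential is surjective, and a general $\Pf(a)$ is a general cubic.
\end{proof}

\begin{lemma}
\label{l_dom}
\begin{enumerate}
\item\label{dom_1} The rational maps
\begin{align*}
(A,l_1,l_2,l_3)&\mapsto\bigl(\Pf(A)+l_1l_2l_3,[l_1],[l_2],[l_3]\bigr)\in\Sym^3V^*\times B^3,\\
(A,x,y)&\mapsto\bigl(\Pf(A)+x^2y,[x],[y]\bigr)\in\Sym^3V^*\times B^2
\end{align*}
are dominant.
\item\label{dom_2} A general quadruple $(A,l_1,l_2,l_3)$ belongs to $\mathcal T$. For general $(A,x,y)$, the triple $(\Pf(A)+x^2y,x,A|_{H_x})$ is good.
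\item\label{dom_3} The three maps $z_i:\mathcal T\to\mathcal J^o$ are dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{dom_1}) The closure $\mathcal H$ of the set of forms $\Pf(A)$ is an irreducible hypersurface in $\Sym^3V^*$ (see \cite{BD} and \cite[Proposition 9.2]{B00}). The forms $G$ with $\mathcal H+\C G=\mathcal H$ make up a proper linear subspace of $\Sym^3V^*$. This subspace is $GL(V)$-invariant, hence zero. So $\mathcal H+\C G$ is dense in $\Sym^3V^*$ for every $G\neq0$. Apply this to $G=l_1l_2l_3$ and to $G=x^2y$, and absorb the scalar in $l_3$ or in $y$.

(\ref{dom_2}) The fourfold is smooth by (\ref{dom_1}). The restrictions of $A$ to the hyperplanes in question are general, so Lemma \ref{l_reg} applies to each of them. In the second case, the extension defined by \eqref{eq_tangent} is $A$ itself, by uniqueness.

(\ref{dom_3}) By symmetry, it suffices to show that
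$$
(A,l_1,l_2,l_3)\mapsto\bigl(\Pf(A)+l_1l_2l_3,\ l_1,\ A|_{H_{l_1}}\bigr)\in\mathcal R
$$
is dominant. Fix $l_1=x$, a regular map $a:H_x\to\Lambda$, and an extension $A_0$ of $a$. We must check that
$$
(N,l_2,l_3)\mapsto\Pf(A_0+xN)+xl_2l_3
$$
dominates the affine space $\Pf(A_0)+x\cdot\Sym^2V^*$. At a point with $N=0$ and $l_2=x$, the image of the differential contains all the forms $x\,(Q_{N'}(A_0)+xl)$ with $N'\in\Lambda$ and $l\in V^*$. Since $a$ is regular, these fill $x\cdot\Sym^2V^*$.
\end{proof}

\subsection{Technical lemmas: fibrations and specialisation}

The first lemma adapts to $J$ the argument given in \cite{AC} for varieties of Picard number one.

\begin{lemma}
\label{l_dich}
Let $Y$ be very general, and let $g:J\dashrightarrow S$ be a non-trivial rational fibration with irreducible general fibre. Then either $g$ factors through $\pi$, or the general fibre of $g$ is of general type.
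\end{lemma}

\begin{proof}
The Hodge structure $H^4(Y,\Q)_{\mathrm{prim}}$ is simple of rank $22$. By Lemma \ref{l_form} it embeds, up to a Tate twist, in $H^2(J,\Q)$. Since $b_2(J)=24$, the space $NS(J)_\Q$ is spanned by an ample class and by $f=\pi^*\cO_B(1)$.

Let $q_J$ be the Beauville--Bogomolov form. We use the following standard facts \cite{Hu}. Birational maps between hyper-K\"ahler manifolds are isomorphisms in codimension one and preserve this form. Two effective divisors without common components have non-negative product. An effective divisor of positive square is big.

A prime divisor contracted by $\widetilde M\to M$ is orthogonal to the pull-back of an ample class of $M$, so its square is negative. It gives a prime divisor $E\subset J$ with $q_J(E)<0$. The two boundary rays of the positive cone in $NS(J)_{\mathbb R}$ lie strictly on opposite sides of $E^\perp$. The ray on which $q_J(E,\cdot)$ is positive is spanned by $f$.

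We may assume that $S$ is projective. Let $\mu:\widetilde J\to J$ be a sequence of blow-ups with smooth centres such that $\tilde g=g\circ\mu$ is a morphism. Let $H$ be a general very ample divisor on $S$, and put $D=\mu_*\tilde g^*H$. The divisor $D$ is non-zero and moves without fixed components. Hence $q_J(D)\geq0$ and $q_J(D,E)\geq0$.

If $q_J(D)=0$, then $D$ is proportional to $f$, so it is numerically trivial on the fibres of $\pi$. It is then disjoint from a general fibre of $\pi$. So $g$ contracts this fibre, and $g$ factors through $\pi$.

If $q_J(D)>0$, then $D$ is big. Write
$$
\mu^*D=\tilde g^*H+\sum m_iR_i,\qquad K_{\widetilde J}=\sum a_iR_i,
$$
where the $R_i$ are the exceptional divisors of $\mu$ and all $a_i\geq1$. On a general fibre $G$ of $\tilde g$, the divisor $\sum m_iR_i|_G=\mu^*D|_G$ is big. Hence $K_G=\sum a_iR_i|_G$ is big.
\end{proof}

\begin{lemma}
\label{l_gt}
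Let $g:J\dashrightarrow S$ be a non-trivial rational fibration whose general fibre is irreducible and of general type. Let $\Psi$ be a dominant rational self-map of $J$ with $g\circ\Psi=\psi\circ g$. Then $\deg\Psi=\deg\psi$, and there is a non-constant $\Psi$-invariant rational function on $J$.
\end{lemma}

\begin{proof}
Let $G_s$ be the fibres of a resolution of $g$. For very general $s$, the varieties $G_s$ and $G_{\psi(s)}$ have the same plurigenera, hence the same positive canonical volume. If $e$ is the degree of the induced map $G_s\dashrightarrow G_{\psi(s)}$, then $\mathrm{vol}(G_s)\geq e\cdot\mathrm{vol}(G_{\psi(s)})$. So $e=1$, and $\deg\Psi=\deg\psi$.

Choose $m$ such that the $m$-canonical map of the generic fibre is birational onto its image, and choose a basis of the $m$-canonical forms over $\C(S)$. For general $s$ we obtain a map $\kappa_s:G_s\dashrightarrow\P^n$, birational onto a non-degenerate subvariety $\overline G_s$. Consider the rational map
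$$
\gamma:J\dashrightarrow\mathrm{Chow}(\P^n)\times\P^n,\qquad z\mapsto\bigl(\overline G_{g(z)},\kappa_{g(z)}(z)\bigr).
$$
Let $W$ be the closure of $PGL_{n+1}\cdot\gamma(J)$. It is irreducible. By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset $W^o\subset W$ has a geometric quotient. Since $W^o$ is invariant, it meets $\gamma(J)$. We get a rational map $\bar\gamma:J\dashrightarrow W^o/PGL_{n+1}$.

The birational map $G_s\dashrightarrow G_{\psi(s)}$ induces an isomorphism on $m$-canonical forms. So $\gamma(z)$ and $\gamma(\Psi(z))$ are in the same orbit for very general $z$, and $\bar\gamma\circ\Psi=\bar\gamma$.

Two general points of $G_s$ have the same image under $\bar\gamma$ only if a projective automorphism of $\overline G_s$ takes one to the other. These automorphisms form a finite group, because $G_s$ is of general type. Since $\dim G_s>0$, the map $\bar\gamma$ is not constant.
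\end{proof}

It remains to pass from a general cubic to an arbitrary smooth one.

\begin{lemma}
\label{l_spec}
Let $\Phi$ be a rational self-map of $\mathcal J^o$ over the space of smooth cubics, and assume that $\Phi^*\sigma=-2\sigma$ on the general fibre. Then, for every smooth cubic $Y_0$, the tenfold $J_0$ attached to $Y_0$ has a rational self-map $\Phi_0$ with $\Phi_0^*\sigma=-2\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal Y\to C$ be a family of smooth cubics over an affine open subset of a general line through the equation of $Y_0$. Let $t$ be a local parameter at the point $0\in C$ corresponding to $Y_0$. Let $\mathcal J_C^o\to C$ be the restricted family and let $K_C$ be its function field. The map $\Phi$ induces an embedding $\Phi^*:K_C\to K_C$ of finite degree which fixes $\C(C)$.

The central fibre of $\mathcal J^o_C$ defines a divisorial valuation $v$ of $K_C$ with $v(t)=1$. Put $w=v\circ\Phi^*$. Then $w(t)=1$, and the residue field of $v$ is a finite extension of that of $w$. So $w$ is also divisorial.

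Choose a smooth model $\mathcal W$ of $K_C$, with a projective morphism $p:\mathcal W\to C$, on which the centres of $v$ and $w$ are smooth prime divisors $D_v$ and $D_w$. Both are components of multiplicity one of the fibre $\mathcal W_0$, and $D_v$ is birational to $J_0$. The map $\Phi$ restricts to a dominant map $\Phi_0:D_v\dashrightarrow D_w$.

The cycle $\mathcal Z$ of Lemma \ref{l_form} can be constructed in the same way over $C$. Extend it to $\mathcal W\times_C\mathcal Y$ from an open set on which $\mathcal W$ and $\mathcal J_C^o$ agree and which meets $D_v$. After shrinking $C$, choose a class in $H^1(\mathcal Y,\Omega^3_{\mathcal Y/C})$ which is non-zero on every fibre. These data give a relative $2$-form $\tau$ on the smooth locus of $p$.

The restrictions $\tau_v$ and $\tau_w$ of $\tau$ to $D_v$ and $D_w$ are induced by cycles on $D_v\times Y_0$ and $D_w\times Y_0$. So they are holomorphic on the whole of these divisors. By Lemma \ref{l_form}, the form $\tau_v$ is a non-zero multiple of the symplectic form of $J_0$. The identity $\Phi^*\tau=-2\tau$ restricts to
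$$
\Phi_0^*\tau_w=-2\tau_v.
$$
Thus both $D_v$ and $D_w$ carry non-zero holomorphic forms of top degree, namely $\tau_v^5$ and $\tau_w^5$.

By \cite{Ko}, the sheaf $R^1p_*\omega_{\mathcal W}$ is torsion free. Hence $h^0(\mathcal W_0,\omega_{\mathcal W_0})$ equals the geometric genus of the general fibre, which is $1$. If $D_v\neq D_w$, then $\omega_{D_v}\oplus\omega_{D_w}$ embeds in $\omega_{\mathcal W_0}=\omega_{\mathcal W}(\mathcal W_0)/\omega_{\mathcal W}$, and this dimension is at least $2$. Therefore $D_v=D_w$, and $\Phi_0$ is the required self-map of $J_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
E.~Amerik and F.~Campana.
\newblock Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial.
\newblock {\em Pure Appl. Math. Q.}, 4:509--545, 2008.

\bibitem{AV}
E.~Amerik and C.~Voisin.
\newblock Potential density of rational points on the variety of lines of a cubic fourfold.
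\newblock {\em Duke Math. J.}, 145:379--408, 2008.

\bibitem{Bai}
C.~Bai.
\newblock On the geometry of the higher dimensional Voisin maps.
\newblock arXiv:2404.10138, 2024.

\bibitem{Ba}
I.~Bazhov.
\newblock On the variety of triangles for a hyper-K\"ahler fourfold constructed by Debarre and Voisin.
\newblock arXiv:1801.06795, 2018.

\bibitem{B00}
A.~Beauville.
\newblock Determinantal hypersurfaces.
\newblock {\em Michigan Math. J.}, 48:39--64, 2000.

\bibitem{B02}
A.~Beauville.
\newblock Vector bundles on the cubic threefold.
\newblock {\em Contemp. Math.}, 312:71--86, 2002.

\bibitem{BD}
A.~Beauville and R.~Donagi.
\newblock La vari\'et\'e des droites d'une hypersurface cubique de dimension 4.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 301:703--706, 1985.

\bibitem{BS}
S.~Bloch and V.~Srinivas.
\newblock Remarks on correspondences and algebraic cycles.
\newblock {\em Amer. J. Math.}, 105:1235--1253, 1983.

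\bibitem{Chen}
X.~Chen.
\newblock Self rational maps of K3 surfaces.
\newblock arXiv:1008.1619, 2010.

\bibitem{Dr}
S.~Druel.
\newblock Espace des modules des faisceaux de rang 2 semi-stables de classes de Chern $c_1=0$, $c_2=2$ et $c_3=0$ sur la cubique de $\P^4$.
\newblock {\em Internat. Math. Res. Notices}, (19):985--1004, 2000.

\bibitem{Hu}
D.~Huybrechts.
\newblock Compact hyperk\"ahler manifolds: basic results.
\newblock {\em Invent. Math.}, 135:63--113, 1999. Erratum: 152:209--212, 2003.

\bibitem{IM}
A.~Iliev and D.~Markushevich.
\newblock The Abel--Jacobi map for a cubic threefold and periods of Fano threefolds of degree 14.
\newblock {\em Doc. Math.}, 5:23--47, 2000.

\bibitem{Ko}
J.~Koll\'ar.
\newblock Higher direct images of dualizing sheaves I.
\newblock {\em Ann. of Math.}, 123:11--42, 1986.

\bibitem{LSV}
R.~Laza, G.~Sacc\`a, and C.~Voisin.
\newblock A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold.
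\newblock {\em Acta Math.}, 218:55--135, 2017.

\bibitem{LPZ}
C.~Li, L.~Pertusi, and X.~Zhao.
\newblock Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations.
\newblock {\em Adv. Math.}, 408, 2022.

\bibitem{MT}
D.~Markushevich and A.~Tikhomirov.
\newblock The Abel--Jacobi map of a moduli component of vector bundles on the cubic threefold.
\newblock {\em J. Algebraic Geom.}, 10:37--62, 2001.

\bibitem{M}
D.~Mumford.
\newblock Rational equivalence of 0-cycles on surfaces.
\newblock {\em J. Math. Kyoto Univ.}, 9:195--204, 1968.

\bibitem{OG}
K.~O'Grady.
\newblock Desingularized moduli spaces of sheaves on a K3.
\newblock {\em J. Reine Angew. Math.}, 512:49--117, 1999.

\bibitem{Ra}
A.~Rapagnetta.
\newblock On the Beauville form of the known irreducible symplectic varieties.
\newblock {\em Math. Ann.}, 340:77--95, 2008.

\bibitem{Ro}
M.~Rosenlicht.
\newblock A remark on quotient spaces.
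\newblock {\em An. Acad. Brasil. Ci.}, 35:487--489, 1963.

\bibitem{Sa}
G.~Sacc\`a.
\newblock Birational geometry of the intermediate Jacobian fibration of a cubic fourfold.
\newblock {\em Geom. Topol.}, 27:1479--1538, 2023.

\bibitem{Verni}
M.~Verni.
\newblock Galois covers of Calabi--Yau manifolds.
\newblock arXiv:2507.14359, 2025.

\bibitem{V04}
C.~Voisin.
\newblock Intrinsic pseudo-volume forms and $K$-correspondences.
\newblock In {\em The Fano Conference}, pages 761--792. Univ. Torino, 2004.

\bibitem{V18}
C.~Voisin.
\newblock Hyper-K\"ahler compactification of the intermediate Jacobian fibration of a cubic fourfold: the twisted case.
\newblock {\em Contemp. Math.}, 712:341--355, 2018.

\bibitem{Vtri}
C.~Voisin.
\newblock Triangle varieties and surface decomposition of hyper-K\"ahler manifolds.
\newblock arXiv:1810.11848, 2018.

\end{thebibliography}

\end{document}
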